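\documentclass{amsproc}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Four-Dimensional Regular Algebras]{The Auslander and Cohen-Macaulay Properties of Four-Dimensional Regular Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

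\begin{abstract}
We prove that every noetherian Artin-Schelter regular algebra of global dimension $4$ has Gelfand-Kirillov dimension $4$, is Auslander-regular, and satisfies the Cohen-Macaulay property. This answers a question of Levasseur for noetherian algebras of dimension $4$. On the way, we establish Grothendieck's bounds on local cohomology for low-dimensional quotients of noetherian regular algebras of any dimension, and a Bogomolov inequality on every quantum $\mathbb P^3$. As an application, we show that a noncommutative quadric is irreducible if and only if it is a domain.
\end{abstract}

\maketitle

\section{Introduction}

We work over a field $k$, which is arbitrary except in Section \ref{ss.quad}.

Noetherian Artin-Schelter regular (AS-regular) algebras are the homogeneous coordinate rings of noncommutative projective spaces. Geometry on these spaces depends on being able to read the dimension of a module from its homological invariants. For a finitely generated module $M$ over a noetherian algebra $S$ of finite global dimension, put $j(M)=\inf\{i\mid \Ext^i_S(M,S)\neq 0\}$. The algebra $S$ is \emph{Auslander-regular} if $j(N)\geq i$ for all such $M$ and all submodules $N\subset \Ext^i_S(M,S)$. It has the \emph{Cohen-Macaulay property} if $j(M)+\GK M=\GK S$ for all such $M\neq 0$.

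Levasseur asked whether every AS-regular algebra is Auslander-regular \cite[6.3.1]{Le}; see \cite[Question 1.1.1]{KM} and \cite{Ro} for recent accounts. Both properties are known in dimension $3$ \cite{ATV,Le}, for noetherian PI algebras \cite{SZ}, for algebras with enough normal elements \cite{Zh}, and for many explicit families, such as the $4$-dimensional Sklyanin algebras \cite{LS}. For a general algebra of dimension $4$ they have had to be assumed. The theory of line schemes in \cite{ShV} assumes them. So does the study of noncommutative quadrics by Mori, Ueyama and Wu \cite{MUW}, who call them condition $(*)$ and point out that no $4$-dimensional quantum polynomial algebra is known to violate it \cite[Remark 3.2]{MUW}.

We show that both properties hold for every noetherian AS-regular algebra of dimension $4$. No assumption is made on the degrees of the generators, on the Gelfand-Kirillov dimension, or on the existence of normal elements.

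Our starting point is the method used by Artin, Tate and Van den Bergh in dimension $3$ \cite{ATV}, which compares the double Ext spectral sequence with Hilbert series. In dimension $4$ this comparison leaves two possibilities open: a large module might have the cohomology of a point, and a module with bounded Hilbert function might have large depth. We exclude the first by showing that a regular element is eventually injective on sections of negative degree. We exclude the second by a recurrence argument in the Zariski topology.

Here is the plan of the paper. Section 2 contains preliminaries on growth, local duality and prime quotients. In Section 3, we prove the following result, in which the ambient algebra may have any dimension. We write $(-)^\vee$ for the graded $k$-dual.

\begin{theorem}[Theorem \ref{thm.G}]
Let $A$ be a graded quotient of a noetherian AS-regular algebra. Suppose that $\GK A\leq 4$ and $H^i_\m(A)=0$ for $i>4$. Then every finitely generated graded $A$-module $M\neq 0$ satisfies
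\[
\GK M=\max\{i\mid H^i_\m(M)\neq 0\},\qquad \GK H^i_\m(M)^\vee\leq i\quad\text{for all } i.
\]
In particular, the balanced dualizing complex of $A$ is graded Auslander.
\end{theorem}

Yekutieli and Zhang obtained the Auslander property of dualizing complexes under the similar submodule condition \cite{YZ}, which is not needed here.

In Section 4, we bound the growth of a $4$-dimensional algebra. The Chern characters in the next statement are defined by Hilbert series.

\begin{theorem}[Theorem \ref{thm.Bog}, Corollary \ref{cor.GK}]
Let $S$ be a noetherian AS-regular algebra of dimension $4$. Then every slope-semistable torsion-free module $E$ satisfies
\[
\ch_1(E)^2\geq 2\rk(E)\ch_2(E).
\]
Moreover, $\GK S=4$.
\end{theorem}

This part borrows three ideas from commutative geometry: Horrocks' method of killing cohomology \cite{Ho}, tilting at a slope \cite{HRS,BMT}, and the positive functionals on Betti tables of Eisenbud and Schreyer \cite{ES}. Restriction to a general line or plane is not available, and numerical functions will take its place.

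In Section 5, we combine these results and apply them to quadrics.

\begin{theorem}[Theorems \ref{thm.main} and \ref{thm.seq}]
The following algebras are Auslander-regular and satisfy the Cohen-Macaulay property:
\begin{enumerate}
\item every noetherian AS-regular algebra of dimension $4$;
\item every quantum polynomial algebra of dimension $d\geq 5$ that has a regular normal sequence of length $d-4$.
\end{enumerate}
\end{theorem}

Thus condition $(*)$ can be removed throughout \cite{MUW}. The ambient algebra of a noncommutative quadric threefold also has both properties. We then settle another point raised in the introduction of \cite{MUW}.

\begin{theorem}[Theorem \ref{thm.quad}]
Let $k$ be algebraically closed of characteristic $0$, let $S$ be a $4$-dimensional quantum polynomial algebra, and let $0\neq f\in S_2$ be normal. Then $S/(f)$ is a domain if and only if $f$ is irreducible.
\end{theorem}

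The noetherian hypothesis is used throughout, and we do not settle Levasseur's question for general algebras of dimension $5$ or more.

\section{Preliminaries}

\subsection{Terminology and Notation}

From now on, $S$ is a left and right noetherian connected graded algebra that is \emph{AS-regular of dimension $d\geq 1$}. This means that $S$ has global dimension $d$, that $\Ext^i_S(k,S)=0$ for $i\neq d$, and that $\Ext^d_S(k,S)\cong k(\ell)$ for some $\ell$. It is a \emph{quantum polynomial algebra} if also $H_S(t)=(1-t)^{-d}$. A \emph{quotient} of $S$ is an algebra $S/I$ with $I$ a proper graded ideal.

Unless stated otherwise, a \emph{module} is a finitely generated graded left or right module, and submodules are graded. We write proofs for right modules; the left versions are symmetric. The groups $\Hom$ and $\Ext$ include maps of all degrees, and $M^*=\Hom_S(M,S)$.

We have $H_S(t)=1/\chi(t)$ with $\chi\in\mathbb Z[t]$, and all roots of $\chi$ are roots of unity \cite{StZ}. A finite free resolution of a module $M$ gives
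\[
H_M(t)=g_M(t)/\chi(t),\qquad g_M\in\mathbb Z[t^{\pm1}].
\]
Let $\delta(M)$ be the order of the pole of $H_M$ at $t=1$, with $\delta(0)=-\infty$. Then $\delta(M)=\GK M$ (cf.\ \cite[Section 2]{ATV}). If $\delta(M)\geq 1$, then $\dim_k M_n$ is eventually a quasi-polynomial of degree $\delta(M)-1$. In particular, $\delta(M)\leq 1$ if and only if the Hilbert function of $M$ is bounded. We put $D=\delta(S)$.

For $\delta(M)\leq m$, define $e_m(M)=\lim_{t\to 1}(1-t)^mH_M(t)$. This function is additive and nonnegative, and it is positive exactly when $\delta(M)=m$. Its values are rational with bounded denominator.

A module $M\neq 0$ is \emph{critical} if $\delta(M/N)<\delta(M)$ for all submodules $N\neq 0$. Every $M\neq 0$ has a critical quotient of the same dimension, because it is noetherian. It also has a critical submodule: among the nonzero submodules of least dimension $m$, take one with $e_m$ least. Hence every module has a finite filtration with critical factors.

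Let $U\neq 0$ be a graded bimodule, finitely generated on both sides, with right annihilator $I$. If $U=\sum Su_i$ with $u_i$ homogeneous, then $s\mapsto(u_is)_i$ embeds $S/I$ in a finite sum of shifts of $U$. Therefore
\begin{equation}\label{eq.bim}
\delta(S/I)=\delta(U).
\end{equation}

\subsection{Local Duality}

For a module $M$, put $K^iM=H^i_\m(M)^\vee$, where $\m=S_{\geq 1}$. The next lemma collects standard consequences of the existence of balanced dualizing complexes.

\begin{lemma}[{\cite[Section 8]{AZ}, \cite{Ye}, \cite[Sections 4--6]{VdB}, \cite[Section 1]{YZ}}]\label{lem.dual}
Let $A$ be a quotient of $S$, and let $M$ be an $A$-module.
\begin{enumerate}
\item $K^iM$ is an $A$-module on the opposite side, and it may be computed over $A$ or over $S$. Up to a shift and a twist by an automorphism, it is $\Ext_S^{d-i}(M,S)$. The module $K^0M$ is finite-dimensional. If $M$ is finite-dimensional, then $K^iM=0$ for $i>0$.
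\item An exact sequence $0\to M'\to M\to M''\to 0$ induces an exact sequence
\[
\cdots\to K^{i+1}M'\to K^iM''\to K^iM\to K^iM'\to K^{i-1}M''\to\cdots.
\]
\item The bimodule $K^iA$ is the same whether $A$ is viewed as a left or a right module, and it is finitely generated on both sides. If $K^iA=0$ for $i>c$, then $K^iM=0$ for $i>c$, and $K^cM\cong\Hom_A(M,K^cA)$.
\item There is a spectral sequence with $E_2^{p,q}=K^pK^qM$ and differentials $E_r^{p,q}\to E_r^{p-r,\,q-r+1}$. We have $E_\infty^{p,q}=0$ for $p\neq q$, and the $E_\infty^{p,p}$ are the factors of a finite filtration of $M$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem.euler}
If $M$ and all the $K^iM$ have dimension at most $m$, then
\begin{equation}\label{eq.euler}
e_m(M)=\sum_i(-1)^{m-i}e_m(K^iM).
\end{equation}
In particular, $D\equiv d\pmod 2$.
\end{lemma}

\begin{proof}
The minimal resolution of $k$ is self-dual, so $\chi(t)=(-1)^dt^\ell\chi(t^{-1})$. Hence the identity of rational functions $H_M(t)=\sum(-1)^iH_{K^iM}(t^{-1})$ holds for free modules. By additivity it holds for all modules. Multiply by $(1-t)^m$ and let $t\to1$. For the last assertion, take $M=S$ and $m=D$.
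\end{proof}

\begin{definition}
A module $M$ \emph{satisfies} (G) if $K^iM=0$ for all $i>\delta(M)$, and $\delta(K^iM)\leq i$ for all $i$.
\end{definition}

By Lemma \ref{lem.dual}(2), condition (G) is preserved by extensions. The following inductive step is modeled on \cite{Zh}.

\begin{lemma}\label{lem.step}
Let $A$ be a quotient of $S$, and let $0\to M'\to M\to C\to0$ be an exact sequence of $A$-modules. Suppose that $M'$ is a twist of $M(-a)$ by a graded automorphism of $A$, where $a>0$. If $C$ satisfies \textup{(G)}, then so does $M$.
\end{lemma}

\begin{proof}
Exactness of $K^iM\to K^iM'\to K^{i-1}C$ gives
\[
\dim_k(K^iM)_{n+a}-\dim_k(K^iM)_n\leq\dim_k(K^{i-1}C)_n.
\]
Since $K^iM$ is bounded below, summing gives $\delta(K^iM)\leq\delta(K^{i-1}C)+1$. In particular, $K^iM=0$ if $K^{i-1}C=0$. Finally, $H_C=(1-t^a)H_M$, so $\delta(C)=\delta(M)-1$.
\end{proof}

\subsection{Prime Quotients}

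Let $B\neq k$ be a prime quotient of $S$. By the graded Goldie theorem \cite{GS}, the homogeneous regular elements of $B$ form an Ore set, the localization $Q$ is graded simple artinian, and some of these elements have positive degree. We write $\cT(B)$ for the class of left or right $B$-modules that are torsion for this Ore set.

\begin{lemma}\label{lem.prime}
Let $m=\delta(B)$, and let $M$ be a $B$-module.
\begin{enumerate}
\item There is an exact sequence $0\to F\to M^+\to T\to0$, where $M^+$ is a direct sum of finitely many (and at least one) shifts of $M$, $F$ is free over $B$, and $T\in\cT(B)$. Moreover, $M\in\cT(B)$ if and only if $\delta(M)<m$.
\item If $M\in\cT(B)$, then $K^iM\in\cT(B)$ for all $i$.
\item There is exactly one $i$ with $\delta(K^iB)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $Q\cong\bigoplus_i V(s_i)$ with $V$ graded simple, and put $M^+=\bigoplus_i M(s_i)$. Every graded $Q$-module is a sum of shifts of $V$, so $M^+\otimes_BQ$ is free. Clearing denominators in a homogeneous basis gives $F$. If $M$ is not torsion, then $F\neq0$, so $\delta(M)=m$. If $M$ is torsion, it is a quotient of a finite sum of shifts of modules $B/xB$ with $x$ homogeneous and regular. These have dimension less than $m$.

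(2) Let $x$ be homogeneous and regular. The kernel of right multiplication by $x$ on $K^iB$ lies in the right torsion submodule, so it has dimension less than $m$. By comparing Hilbert series, so does the cokernel. Lemma \ref{lem.dual}(2) now shows that every $K^i(B/xB)$ is torsion.

For any torsion $M$, choose an exact sequence $0\to M'\to T\to M\to 0$ with $T$ a finite sum of shifts of modules $B/xB$. Since $K^{i+1}M'\to K^iM\to K^iT$ is exact, the assertion follows by descending induction on $i$.

(3) Let $\Sigma=\{i\mid\delta(K^iB)=m\}$. By (1) and (2), $\delta(K^pM)=m$ if and only if $\delta(M)=m$ and $p\in\Sigma$. Thus $K^pK^qB$ has dimension $m$ exactly when $p,q\in\Sigma$. The spectral sequence converges to $B$, so $\Sigma\neq\varnothing$. Take $p=\max\Sigma$ and $q=\min\Sigma$. Every differential into $E_r^{p,q}$ has torsion source, and every differential out of it has torsion target. Hence $E_\infty^{p,q}\neq0$, and so $p=q$.
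\end{proof}

When $D=d\leq4$, the next lemma is \cite[Theorem 3.9]{ATV}. We need it for $d=4$ before $D$ is known, so we give a proof.

\begin{lemma}\label{lem.dom}
$S$ is a domain.
\end{lemma}

\begin{proof}
Suppose that some nonzero graded right ideal has dimension less than $D$. Choose such a right ideal $U$ whose annihilator $\mathfrak p$ is maximal. Then $B=S/\mathfrak p$ is prime, and $B\neq k$ because $\Hom_S(k,S)=0$. The ideal $SU$ is a finite sum of left multiples of $U$, and its right annihilator is $\mathfrak p$. By \eqref{eq.bim}, $m:=\delta(B)=\delta(SU)<D$.

Since $SU\subset\Hom_S(B,S)$, we have $\delta(K^dB)=m$. By Lemma \ref{lem.prime}(3), $L^i=\Ext_S^i(B,S)$ has dimension less than $m$ for $i>0$. Let $F_\bullet$ be a finite free resolution of the right $S$-module $B$, so that $\Hom_S(F_\bullet,B)=B\otimes_SF_\bullet^*$. As a graded vector space, $\Ext^n_S(B,B)$ is then filtered by subquotients of the spaces $\Tor_j^S(B,L^{n+j})$, hence of the spaces $F_j\otimes_SL^{n+j}$. So for $n>0$ we have $(1-t)^mH_{\Ext^n(B,B)}(t)\to0$ as $t\to1^-$. On the other hand, $\Hom_S(B,B)=B$ and
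\[
\sum_n(-1)^nH_{\Ext^n(B,B)}(t)=g_B(t^{-1})H_B(t).
\]
It follows that $g_B(1)=1$. Thus $m=D$, a contradiction.

Consequently, the integer $g_U(1)$ is positive for every graded right ideal $U\neq0$. Let $a\neq0$ be homogeneous, with right annihilator $U$. Then $g_{aS}(1)+g_U(1)=1$, so $U=0$.
\end{proof}

\section{Local Cohomology in Dimension at Most Four}

In this section, $d$ is arbitrary. We prove two lemmas on growth, use them to establish (G) for torsion modules over a prime quotient, and then pass to all modules.

\subsection{Two Lemmas on Growth}

\begin{lemma}\label{lem.rec}
If $\delta(M)\leq1$ and $K^0M=K^1M=0$, then $M=0$.
\end{lemma}

\begin{proof}
Suppose that $M\neq0$. Then $\delta(M)=1$, as $K^0M=0$. By hypothesis, $\Hom_S(W,M)=\Ext^1_S(W,M)=0$ for every finite-dimensional module $W$. So for all $N\geq1$ and $n\in\mathbb Z$,
\begin{equation}\label{eq.back}
M_{n-N}\cong\Hom_S(S_{\geq N}(N),M(n))_0.
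\end{equation}
Choose $c\geq1$ such that $\Tor_1^S(k,k)$ and $\Tor_2^S(k,k)$ lie in degrees at most $c$. Then $\Tor_i^S(S_{\geq N},k)\cong\Tor_{i+1}^S(S/S_{\geq N},k)$ lies in degrees $N,\dots,N+c-1$ for $i=0,1$. Thus $S_{\geq N}(N)$ has generators and relations in degrees $a_u$ and $b_v$ with $0\leq a_u,b_v<c$. The essential point is that $c$ does not depend on $N$. The right side of \eqref{eq.back} is the kernel of a map
\begin{equation}\label{eq.window}
\bigoplus_uM_{n+a_u}\longrightarrow\bigoplus_vM_{n+b_v},
\end{equation}
whose components are multiplications by elements of $S$ that do not depend on $n$.

The Hilbert function of $M$ is eventually periodic. So there is a progression $\Lambda=\{n_1,n_1+\pi,n_1+2\pi,\dots\}$ on which $\dim_kM_{n+i}$ is constant for each $0\leq i<c$, and on which $M_n\neq0$. Choose bases of the spaces $M_n$. For $n\in\Lambda$, the multiplication maps
\[
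M_{n+i}\otimes_k S_{j-i}\to M_{n+j}\qquad(0\leq i\leq j<c)
\]
then define a point $z_n$ of one fixed finite-dimensional vector space $Y$. The matrix of \eqref{eq.window} is $\Theta_N(z_n)$ for a matrix $\Theta_N$ of linear functions on $Y$. The set $Y_N=\{z\in Y\mid\ker\Theta_N(z)\neq0\}$ is Zariski closed, and by \eqref{eq.back},
\[
z_n\in Y_N\iff M_{n-N}\neq0 .
\]

Let $Z_r$ be the Zariski closure of $\{z_n\mid n\in\Lambda,\ n\geq r\}$. This descending chain stabilizes, so there is $n_0\in\Lambda$ with $z_{n_0}\in Z_r$ for all $r$. If $N$ is a positive multiple of $\pi$, then $z_n\in Y_N$ for all $n\in\Lambda$ with $n\geq n_1+N$. Hence $z_{n_0}\in Z_{n_1+N}\subset Y_N$, that is, $M_{n_0-N}\neq0$. This is impossible for large $N$, because $M$ is bounded below.
\end{proof}

\begin{lemma}\label{lem.hyp}
Let $B$ be a prime quotient of $S$, and let $N$ be a critical $B$-module of dimension $m\geq2$. If $\delta(B)\leq m+1$, then $\delta(K^1N)\leq1$.
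\end{lemma}

\begin{proof}
Put $\Gamma=\varinjlim_r\Hom_B(B_{\geq r},N)$. This is a graded $B$-module, not necessarily finitely generated, and there is an exact sequence
\[
0\to N\to\Gamma\to H^1_\m(N)\to0 .
\]
In particular, each $\Gamma_n$ is finite-dimensional. By construction, every nonzero submodule of $\Gamma$ meets $N$.

Let $C$ be a critical $B$-module with $\delta(C)\leq m$. We claim that $\Hom_B(C,\Gamma)_n=0$ for $n\ll0$. The image of a nonzero map of degree $n$ contains a nonzero submodule of $N$, so it has dimension at least $m$. Hence $\delta(C)=m$ and the map is injective. If $\pi$ is a period of the Hilbert quasi-polynomial of $C$, we obtain
\[
\max_{0\leq i<\pi}\dim_kC_{i-n}\leq\max_{0\leq i<\pi}\dim_k\Gamma_i .
\]
The right side is constant. The left side tends to infinity as $n\to-\infty$, because $m\geq2$. This proves the claim.

Now let $x\in B$ be regular of degree $a>0$. Then $\delta(B/xB)\leq m$. Applying the claim to the factors of a critical filtration gives $\Hom_B(B/xB,\Gamma)_n=0$ for $n\ll0$. In other words, $x:\Gamma_n\to\Gamma_{n+a}$ is injective for $n\ll0$. Therefore $\dim_k\Gamma_n$ is bounded as $n\to-\infty$, and $K^1N$ has bounded Hilbert function.
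\end{proof}

\subsection{Torsion Modules}

\begin{proposition}\label{prop.tor}
Let $B\neq k$ be a prime quotient of $S$, and let $m\geq3$ be an odd integer with $\delta(B)\leq m+1$. Suppose that $K^iM=0$ for all $i\geq4$ and all $M\in\cT(B)$.
\begin{enumerate}
\item $\delta(K^1M)<m$ and $\delta(K^2M)<m$ for every $M\in\cT(B)$.
\item If $m=3$, then every $M\in\cT(B)$ satisfies \textup{(G)}.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem.prime}, all modules below lie in $\cT(B)$ and have dimension at most $m$. In the spectral sequence of $M\in\cT(B)$, the term $E_2^{p,q}$ vanishes unless $0\leq p,q\leq3$. Also, $E_2^{p,0}=0$ for $p>0$, and $E_2^{0,q}$ is finite-dimensional. We obtain the following facts.
\begin{itemize}
\item[(a)] $K^3K^1M=0$.
\item[(b)] $K^2K^1M$ and $K^2K^3M$ are finite-dimensional.
\item[(c)] There is a map $K^3K^2M\to K^1K^1M$ with finite-dimensional kernel.
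\item[(d)] If $q\geq2$ and $K^iM=0$ for $i>q$, then $K^0K^qM=K^1K^qM=0$.
\end{itemize}
Indeed, each term on the left is off the diagonal and receives no nonzero differential, so it must be killed by outgoing differentials. Their possible targets are $E^{1,0}$ in (a), $E^{0,0}$ and $E^{0,2}$ respectively in (b), $E^{1,1}$ and $E^{0,0}$ in (c), and none in (d).

(1) Suppose that $L=K^1M$ has dimension $m$, and let $N$ be a critical quotient of $L$ of dimension $m$. Since $K^4$ vanishes on $\cT(B)$, the module $K^3N$ embeds in $K^3L$, which is zero by (a). By Lemma \ref{lem.hyp}, $\delta(K^1N)\leq1$. Since $m$ is odd, \eqref{eq.euler} gives
\[
0<e_m(N)=-e_m(K^2N)\leq0,
\]
a contradiction. So $\delta(K^1M)<m$ for all $M\in\cT(B)$.

Next let $L=K^2M$. By (c) and what was just proved, $K^3L$ and $K^1L$ have dimension less than $m$. Hence $e_m(L)=-e_m(K^2L)$, and both sides vanish.

(2) Let $L=K^1M$. By (1), $L$ and $K^1L$ have dimension at most $2$. By (a), (b) and \eqref{eq.euler}, we get $e_2(L)=-e_2(K^1L)$, so $\delta(L)\leq1$. Together with (1), this proves $\delta(K^iM)\leq i$ for all $i$. It remains to prove the vanishing statement in (G).

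Suppose that $\delta(M)\leq2$, and let $L=K^3M$. By \eqref{eq.euler}, $e_3(L)=e_3(M)=0$, so $\delta(L)\leq2$. The same argument applied to $L$ gives $\delta(K^3L)\leq2$. By (b) and (d), $K^2L$ is finite-dimensional and $K^0L=K^1L=0$. Hence $e_2(L)=-e_2(K^3L)$, and so $\delta(L)\leq1$. Lemma \ref{lem.rec} now gives $L=0$.

Suppose that $\delta(M)\leq1$, and let $L=K^2M$. Since $K^3M=0$ and $\delta(K^1M)\leq 1$, we have $e_2(L)=e_2(M)=0$. By (d), $K^0L=K^1L=0$, so again $L=0$ by Lemma \ref{lem.rec}. The case $\delta(M)\leq0$ is covered by Lemma \ref{lem.dual}(1).
\end{proof}

\subsection{Arbitrary Modules}

\begin{theorem}\label{thm.G}
Let $A$ be a quotient of $S$ such that $\delta(A)\leq4$ and $K^iA=0$ for $i>4$. Then every $A$-module $M$ satisfies \textup{(G)}. Consequently:
\begin{enumerate}
\item if $M\neq0$, then $\delta(M)=\max\{i\mid K^iM\neq0\}$;
\item if $N\subset K^iM$, then $K^jN=0$ for $j>i$; that is, the balanced dualizing complex of $A$ is graded Auslander.
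\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem.dual}(3), $K^i$ vanishes on all $A$-modules for $i>4$. We prove (G) for the modules over each quotient $B$ of $A$, by induction on $m=\delta(B)$. Every $B$-module is filtered by modules over prime quotients of $B$, so we may assume that $B$ is prime. The case $B=k$ is clear.

Put $\omega=K^4B$, so that $K^4M=\Hom_B(M,\omega)$ for right $B$-modules $M$. The right torsion submodule $U$ of $\omega$ is a sub-bimodule with $\delta(U)<m\leq4$. If $U\neq0$, then by \eqref{eq.bim} it is a module over a quotient of $B$ of smaller dimension. By induction it satisfies (G), so $\Hom_B(U,\omega)=K^4U=0$, which is absurd. Thus $\omega$ is torsion-free on the right, and likewise on the left. It follows that $K^4$ vanishes on $\cT(B)$.

By Proposition \ref{prop.tor}(2), all torsion $B$-modules satisfy (G). Choose a regular $x\in B$ of degree $a>0$. Lemma \ref{lem.step}, applied to $0\to B(-a)\to B\to B/xB\to0$, shows that $B$ satisfies (G). By Lemma \ref{lem.prime}(1), so does every $B$-module.

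For $m=\delta(M)$, (G) and \eqref{eq.euler} give $e_m(K^mM)=e_m(M)>0$, which proves (1). Assertion (2) follows from (G) for $M$ and for $N$.
\end{proof}

\section{A Bogomolov Inequality}

In this section, $d=4$. By Lemmas \ref{lem.euler} and \ref{lem.dom}, $S$ is a domain and $D$ is even. If $D\leq4$, then Theorem \ref{thm.G} applies to $S$, and $K^4S\neq0$ forces $D=4$. So $D\geq4$ in all cases, and our aim is to exclude $D>4$. A reader interested only in quantum polynomial algebras may skip to Section 5.

\subsection{Slopes and the Discriminant}

For a module $M$ with $g_M=\sum a_jt^j$ and for $s\in\mathbb R$, put
\[
\ch_i^s(M)=\frac1{i!}\sum_ja_j(s-j)^i,\qquad\ch_i=\ch_i^0,\qquad\rk=\ch_0 .
\]
These functions are additive, so they extend to the bounded derived category. The function $e^{su}g_M(e^{-u})=\sum_i\ch_i^s(M)u^i$ is nonnegative for $u>0$. For $M\neq0$, it vanishes to order $D-\delta(M)$ at $u=0$. Therefore
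\begin{equation}\label{eq.pos}
\ch_i^s(M)=0\ \text{ for } i<D-\delta(M),\qquad \ch^s_{D-\delta(M)}(M)=\ch_{D-\delta(M)}(M)>0 .
\end{equation}
Define
\begin{align*}
h^0(M,s)&=\sup\{\ch_1^s(N)\mid N\subset M\},\\
h^1(M,s)&=h^0(M,s)-\ch_1^s(M)=\sup\{-\ch_1^s(M/N)\mid N\subset M\}.
\end{align*}
These functions stand in for the cohomology of the restriction of $M$ to a general line. We write $y_+=\max(y,0)$.

\begin{lemma}\label{lem.h}
\begin{enumerate}
\item If $0\to M'\to M\to M''\to0$ is exact, then for each $s$ we have $h^0(M')\leq h^0(M)$, $h^1(M'')\leq h^1(M)$, and $h^i(M)\leq h^i(M')+h^i(M'')$.
\item If $F=\bigoplus_u S(-j_u)$, then $h^0(F,s)=\sum(s-j_u)_+$ and $h^1(F,s)=\sum(j_u-s)_+$. If $T$ is torsion, then $h^0(T,s)=\ch_1(T)$ and $h^1(T,s)=0$.
\item The suprema are attained. As functions of $s$, both $h^i(M,s)$ are nonnegative and continuous, $h^0$ is nondecreasing, and $h^1$ is nonincreasing.
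\item If $E$ is torsion-free, then $h^0(E,s)=0$ for $s\ll0$, and $h^1(E,s)=0$ for $s\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two inequalities are clear. For the last, split a submodule of $M$ into its intersection with $M'$ and its image in $M''$.

(2) Torsion modules have rank $0$ and $\ch_1\geq0$ by \eqref{eq.pos}, which gives the second statement. Every proper quotient of $S(-j)$ is torsion, so $h^0(S(-j),s)=(s-j)_+$. For general $F$, use (1) and the summand generated in degrees at most $s$.

(3), (4) A torsion-free module embeds in a free module, and it is also a quotient of a free module. With (1) and (2), this proves (4) and shows that $h^0$ is always finite. Now $\ch_1^s(N)=\ch_1(N)+s\rk N$, where $\ch_1(N)$ is an integer and $\rk N\in\{0,\dots,\rk M\}$. So $h^0(M,s)$ is a maximum of finitely many affine functions of $s$, and (3) follows.
\end{proof}

For a torsion-free module $E$, define
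\[
\Delta(E)=\int_{-\infty}^sh^0(E,y)\,dy+\int_s^\infty h^1(E,y)\,dy-\ch_2^s(E).
\]
The derivative with respect to $s$ is $h^0-h^1-\ch_1^s=0$, so $\Delta(E)$ does not depend on $s$. By Lemma \ref{lem.h}, $\Delta$ vanishes on free modules, and
\begin{equation}\label{eq.sub}
\Delta(E)\leq\Delta(E')+\Delta(E'')
\end{equation}
for every exact sequence $0\to E'\to E\to E''\to0$ of torsion-free modules. If $E'\subset E$ and $\delta(E/E')\leq D-2$, then $E'$ and $E$ have the same functions $h^0$ and $h^1$. In that case \eqref{eq.pos} gives
\begin{equation}\label{eq.codim}
\Delta(E')=\Delta(E)+\ch_2(E/E')\geq\Delta(E),
\end{equation}
with equality if $E/E'$ is finite-dimensional.

A torsion-free module $E\neq0$ is \emph{slope-semistable} if $\ch_1(N)/\rk N\leq\ch_1(E)/\rk E$ for all submodules $N\neq0$.

\begin{theorem}\label{thm.Bog}
Every torsion-free module $E$ satisfies $\Delta(E)\geq0$. If $E$ is slope-semistable, then $\ch_1(E)^2\geq2\rk(E)\ch_2(E)$.
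\end{theorem}

\begin{proof}
Since $S$ is a domain, $K^4$ vanishes on $\cT(S)$. Apply Proposition \ref{prop.tor}(1) with $B=S$ and $m=D-1$. It gives $\delta(\Ext^2_S(M,S))\leq D-2$ for all torsion modules $M$, and hence for all modules by Lemma \ref{lem.prime}(1).

The map $E\to E^{**}$ is injective, and its cokernel is $\Ext^2_S(\operatorname{Tr}E,S)$, where $\operatorname{Tr}E$ is the Auslander transpose. By \eqref{eq.codim}, $\Delta(E)\geq\Delta(E^{**})$. We may therefore assume that $E$ is the dual of a module, hence a second syzygy. Then $E$ has projective dimension at most $2$. Moreover, $W=\Ext^2_S(E,S)$ has the form $\Ext^4_S(-,S)$, so it is finite-dimensional.

Homogeneous generators of $\Ext_S^1(E,S)$ define an extension
\[
0\to F\to V\to E\to0
\]
with $F$ free and $\Ext^1_S(V,S)=0$. We have $\Ext^2_S(V,S)=W$, and $V$ has a free resolution $0\to P_2\to P_1\to P_0$. Its dual gives an exact sequence
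\[
0\to V^*\to P_0^*\to P_1^*\to P_2^*\to W\to0 .
\]
Since $d=4$, this extends to a free resolution $0\to P_{-2}^*\to P_{-1}^*\to P_0^*\to P_1^*\to P_2^*$ of $W$. Now dualize again. As $\Ext^i_S(W,S)=0$ for $i<4$, we obtain an exact sequence
\[
0\to V\to P_{-1}\to P_{-2}\to\Ext^4_S(W,S)\to0 .
\]
The image $Z$ of $P_{-1}$ has finite codimension in $P_{-2}$, so $\Delta(Z)=0$ by \eqref{eq.codim}. Applying \eqref{eq.sub} twice gives
\[
0=\Delta(P_{-1})\leq\Delta(V)+\Delta(Z)=\Delta(V)\leq\Delta(F)+\Delta(E)=\Delta(E).
\]

For the second assertion, let $E$ be slope-semistable and take $s=-\ch_1(E)/\rk E$. Then $h^0(E,s)=h^1(E,s)=0$, so both integrals in $\Delta(E)$ vanish by monotonicity. Thus $\Delta(E)=-\ch_2^s(E)=\ch_1(E)^2/(2\rk E)-\ch_2(E)$.
\end{proof}

\subsection{Betti Numbers and Growth}

Fix $s\in\mathbb R$, and let $\cP$ be the class of right modules $M$ with $h^1(M,s)=0$. It is closed under quotients and extensions, and it contains all torsion modules. Let $\cN$ be the class of right modules with no nonzero submodule in $\cP$. Since all modules are noetherian, $(\cP,\cN)$ is a torsion pair. We have $S(-j)\in\cP$ for $j\leq s$, and $S(-j)\in\cN$ for $j>s$.

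A submodule of $M$ at which $h^0(M,s)$ is attained lies in $\cP$. So modules in $\cN$ are torsion-free and have $h^0(-,y)=0$ for $y\leq s$. Modules in $\cP$ have $h^1(-,y)=0$ for $y\geq s$.

By \cite{HRS}, the complexes $X$ with $H^{-1}X\in\cN$, $H^0X\in\cP$ and no other cohomology form the heart $\cH$ of a bounded t-structure on the bounded derived category. We write $\cH^j$ for its cohomology functors.

\begin{lemma}\label{lem.tilt}
Let $F$ be a free module.
\begin{enumerate}
\item If $F\in\cP$, then every quotient $C$ of $F$ in $\cH$ has $\ch_2^s(C)\geq0$.
\item If $F\in\cN$, then every subobject $X$ of $F[1]$ in $\cH$ has $\ch_2^s(X)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel $X$ of $F\to C$ is a module in $\cP$, and there is an exact sequence $0\to H^{-1}C\to X\to F$. Since $H^{-1}C\in\cN$, the module $X$ is torsion-free, and $h^0(X,y)\leq h^0(F,y)$ for $y\leq s$. By Theorem \ref{thm.Bog},
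\[
\ch_2^s(X)\leq\int_{-\infty}^sh^0(X,y)\,dy\leq\int_{-\infty}^sh^0(F,y)\,dy=\ch_2^s(F).
\]

(2) The quotient $F[1]/X$ is $Y[1]$ for some $Y\in\cN$, and there is an exact sequence $F\to Y\to H^0X\to0$. Since $H^0X\in\cP$, we have $h^1(Y,y)\leq h^1(F,y)$ for $y\geq s$. By Theorem \ref{thm.Bog},
\[
\ch_2^s(Y)\leq\int_s^\infty h^1(Y,y)\,dy\leq\int_s^\infty h^1(F,y)\,dy=\ch_2^s(F).
\]
Finally, $\ch_2^s(X)=\ch_2^s(Y)-\ch_2^s(F)$.
\end{proof}

\begin{proposition}\label{prop.betti}
Let $M$ be a module of projective dimension at most $3$, with $g_M=\sum a_jt^j$. Then $\sum_ja_j(s-j)_+^2\geq0$ for all $s\in\mathbb R$.
\end{proposition}

\begin{proof}
Let $G=(G_3\to G_2\to G_1\to G_0)$ be the minimal free resolution of $M$. Let $G'$ be the subcomplex formed by the summands generated in degrees at most $s$, and put $G''=G/G'$. Then $G_i'\in\cH$ and $G_i''[1]\in\cH$ for all $i$. Filtering $G'$ and $G''$ by their terms shows that
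\begin{itemize}
\item $\cH^j(G')=0$ for $j>0$, and $\cH^0(G')$ is a quotient of $G_0'$;
\item $\cH^j(G'')=0$ for $j<-2$, and $\cH^{-2}(G'')$ is a subobject of $G_3''[1]$.
\end{itemize}
Since $M$ is a module, $\cH^j(M)=0$ for $j<0$. The triangle $G'\to M\to G''$ therefore gives $\cH^j(G')\cong\cH^{j-1}(G'')$ for $j<0$. So $\cH^j(G')$ vanishes unless $j\in\{-1,0\}$, and $\cH^{-1}(G')$ is a subobject of $G_3''[1]$. By Lemma \ref{lem.tilt},
\[
\frac12\sum_ja_j(s-j)_+^2=\ch_2^s(G')=\ch_2^s(\cH^0(G'))-\ch_2^s(\cH^{-1}(G'))\geq0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor.GK}
$\GK S=4$.
\end{corollary}

\begin{proof}
Suppose that $D\geq5$. Let $\lambda=\deg\chi$, choose $N>3\lambda$, and put $b=N+\lambda$. The right ideal $M=S_{\geq N}$ has projective dimension at most $3$, and
\[
g_M=\sum_j a_jt^j=\chi(t)H_M(t)=1-\chi(t)H_{S/M}(t).
\]
Hence $a_j=0$ unless $N\leq j\leq b$. Moreover, $(1-t)^5$ divides $g_M-1$, so $\sum a_jq(j)=q(0)$ for every polynomial $q$ of degree at most $4$.

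Put $\varphi(s)=\sum a_j(s-j)_+^2$, which is nonnegative by Proposition \ref{prop.betti}. Then
\begin{align*}
\int_N^b\varphi(s)\,ds&=\sum_ja_j\frac{(b-j)^3}3=\frac{b^3}3,\\
\int_N^b(b-s)\varphi(s)\,ds&=\sum_ja_j\frac{(b-j)^4}{12}=\frac{b^4}{12}.
\end{align*}
The second integral is at most $\lambda$ times the first. So $b\leq4\lambda$, contrary to the choice of $N$.
\end{proof}

\section{Regular Algebras and Noncommutative Quadrics}

In this section, we deduce the main theorems and apply them to quadrics.

\subsection{The Auslander and Cohen-Macaulay Properties}

\begin{lemma}\label{lem.ACM}
Let $d$ be arbitrary. If every $S$-module satisfies \textup{(G)}, then $\GK S=d$, and $S$ is Auslander-regular with the Cohen-Macaulay property.
\end{lemma}

\begin{proof}
Condition (G) for $S$ gives $d\leq D$ and $D=\delta(K^dS)\leq d$. So $D=d$.

Now let $M$ be finitely generated, but not necessarily graded. Filter $S$ by degree and give $M$ a good filtration. Then $\GK M=\delta(\operatorname{gr}M)$, and $\GK$ is exact on finitely generated modules \cite[Chapter 6]{KL}. Moreover, $\Ext^i_S(M,S)$ has a good filtration whose associated graded module is a subquotient of $\Ext^i_S(\operatorname{gr}M,S)$ \cite[Section 3]{Bj}. So (G) for $\operatorname{gr}M$ gives
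\[
j(M)\geq d-\GK M,\qquad\GK\Ext^i_S(M,S)\leq d-i .
\]
If $N\subset\Ext^i_S(M,S)$, it follows that $j(N)\geq d-\GK N\geq i$. This is the Auslander condition.

By the double Ext spectral sequence, $M$ is filtered by subquotients of the modules $\Ext^i(\Ext^i(M,S),S)$ with $i\geq j(M)$. Hence $\GK M\leq d-j(M)$, which proves the Cohen-Macaulay property.
\end{proof}

\begin{theorem}\label{thm.main}
Every noetherian AS-regular algebra of dimension $4$ has Gelfand-Kirillov dimension $4$, is Auslander-regular, and satisfies the Cohen-Macaulay property.
\end{theorem}

\begin{proof}
By Corollary \ref{cor.GK}, Theorem \ref{thm.G} applies with $A=S$. Now use Lemma \ref{lem.ACM}.
\end{proof}

\begin{theorem}\label{thm.seq}
Let $S$ be a noetherian AS-regular algebra of dimension $d\geq5$ with $\GK S\leq d$, for instance a quantum polynomial algebra. Suppose that $S$ has a regular normal sequence $f_1,\dots,f_{d-4}$ of homogeneous elements of positive degree. Then $S$ is Auslander-regular and satisfies the Cohen-Macaulay property.
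\end{theorem}

\begin{proof}
Put $A^{(i)}=S/(f_1,\dots,f_i)$. The algebra $A^{(d-4)}$ has $\delta\leq4$. By the Rees lemma, $\Ext^j_S(A^{(d-4)},S)=0$ for $j\neq d-4$. So all $A^{(d-4)}$-modules satisfy (G), by Theorem \ref{thm.G}.

Suppose that all $A^{(i)}$-modules satisfy (G), and let $M$ be an $A^{(i-1)}$-module. The submodule $M'$ of elements killed by a power of $f_i$ is filtered by $A^{(i)}$-modules, so it satisfies (G). On $N=M/M'$ the element $f_i$ acts injectively, and $Nf_i$ is a twist of $N(-\deg f_i)$. So $N$ satisfies (G) by Lemma \ref{lem.step}, and hence so does $M$. By descending induction on $i$, all $S$-modules satisfy (G), and Lemma \ref{lem.ACM} applies.
\end{proof}

\subsection{Irreducible Quadrics}\label{ss.quad}

Let $k$ be algebraically closed of characteristic $0$. Let $S$ be a $4$-dimensional quantum polynomial algebra, and let $0\neq f\in S_2$ be normal. By Theorem \ref{thm.main}, $A=S/(f)$ is a noncommutative quadric in the sense of \cite[Definition 3.3]{MUW}. We use three known facts.
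\begin{itemize}
\item $A$ is Koszul, and its quadratic dual has a regular normal element $w\in A^!_2$ such that $A^!/(w)=S^!$ is finite-dimensional \cite{ST}.
\item For every $A$-module $M$, the module $M_{\geq n}(n)$ has a linear free resolution for $n\gg0$ \cite{Jo}.
\item If $f$ is irreducible, then $C(A)=A^![w^{-1}]_0$ is isomorphic to $M_2(k)\times M_2(k)$ or to $M_2(k[x]/(x^2))$ \cite[Proposition 3.5]{MUW}.
\end{itemize}

\begin{theorem}\label{thm.quad}
The algebra $A=S/(f)$ is a domain if and only if $f$ is irreducible.
\end{theorem}

\begin{proof}
A factorization $f=uv$ with $u,v\in S_1$ gives zero divisors in $A$. Conversely, let $f$ be irreducible. Then every finite-dimensional $C(A)$-module has even dimension.

We claim that $e_3(M)$ is even for every $A$-module $M$. We may assume that $M$ has a linear resolution. Then $X=\bigoplus_i\Ext^i_A(M,k)$ is finitely generated over the noetherian algebra $A^!$. The kernel and cokernel of $w$ on $X$ are finitely generated over $S^!$, so they are finite-dimensional. Hence, for $i\gg0$, $X_i=X[w^{-1}]_i$ is a $C(A)$-module and has even dimension. It follows that $H_X(t)\equiv q(t)\pmod 2$ for some $q\in\mathbb Z[t]$.

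Since $H_M(t)=H_X(-t)H_A(t)$ and $H_A(t)=(1+t)/(1-t)^3$, we get
\[
(1-t)^3H_M(t)\equiv(1+t)q(-t)\pmod 2 .
\]
The left side lies in $\mathbb Z[t^{\pm1}]$, because $\delta(M)\leq3$. Setting $t=1$ proves the claim.

Let $U\neq0$ be a graded right ideal of $A$. By the Rees lemma, $\Ext^1_S(U,S)\cong\Hom_A(U,A)$ up to a shift and a twist, and the latter is nonzero. So $K^3U\neq0$, and Theorem \ref{thm.G} gives $\delta(U)=3$. By the claim, $e_3(U)\geq2$.

Finally, let $a\in A$ be nonzero and homogeneous, with right annihilator $U$. Then $e_3(aA)+e_3(U)=e_3(A)=2$, which forces $U=0$. Therefore $A$ is a domain.
\end{proof}

\end{document}
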